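# Vizing's 2-factor conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vizing conjectured in 1965 that every edge-chromatic critical graph has a 2-factor. We disprove this for every maximum degree $k\ge 13$. For each such $k$ there are infinitely many triangle-free $k$-critical graphs in which every family of disjoint cycles misses a fixed positive proportion of the vertices. There are also counterexamples of minimum degree $k-1$. The main tool holds for all $k\ge3$: the sets of boundary colourings of $k$-edge-colouring gadgets are closed under union.

## 1. Introduction

By Vizing's theorem [17], a simple graph of maximum degree $k$ has chromatic index $k$ or $k+1$. The graph is *$k$-critical* if its chromatic index is $k+1$ and every proper subgraph is $k$-edge-colourable.

**Conjecture (Vizing [18], 1965).** Every $k$-critical graph has a 2-factor.

### Previous results

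The conjecture was known for a $k$-critical graph on $n$ vertices in the following cases:

- the graph is overfull (Grünewald and Steffen [5]);
- $k\ge 6n/7$ (Luo and Zhao [10]), and later $k\ge n/2$ (Chen and Shan [3]);
- $k\ge n/3$ and the graph is $3/2$-tough (Kanno and Shan [7]);
- $n$ is large and $k\ge 2\lfloor (n-1)/8\rfloor$ (Chen, Folz and Shan [2], November 2026).

A second line of work approaches the conjecture through weaker factors; see the survey [1]. Isolated-vertex conditions characterise the existence of many such factors, and Wolf [20] gave the characterisation for every rational isolated toughness below 1. Klopp and Steffen [8] used conditions of this kind to show that every critical graph has a factor whose components are cycles or copies of $K_{1,1}$ or $K_{1,2}$. Steffen and Wolf [14] found an even factor in every $k$-critical graph with at most $2k-6$ vertices of degree 2.

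### New results

**Theorem 1.** For every $k\ge13$ there are a constant $c_k>0$ and infinitely many triangle-free $k$-critical graphs $H$ with the following property. Every spanning subgraph of $H$ of maximum degree at most 2 has at least $c_k|V(H)|$ vertices of degree less than 2. In particular, $H$ has no 2-factor.

**Corollary 2.** For every $k\ge 13$ there are infinitely many $k$-critical graphs of minimum degree $k-1$ with no 2-factor.

The construction rests on a general theorem about edge-colourings. A *gadget* is a loopless multigraph with a list of half-edges, called *terminals*. Each terminal is incident with one vertex, and every vertex has degree at most $k$, counting terminals. A *colouring* assigns colours from $[k]=\{1,\dots,k\}$ to the edges and terminals so that the colours at each vertex are distinct. A gadget with $n$ terminals *realises* the relation $\Gamma\subseteq[k]^n$ formed by the restrictions of its colourings to the terminals.

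**Theorem 3.** Let $k\ge3$. If $\Gamma_1,\Gamma_2\subseteq[k]^n$ are realisable, then so is $\Gamma_1\cup\Gamma_2$.

### The idea

We build a multigraph that is not $k$-edge-colourable and contains many copies of a gadget called a *cell*. Each cell has one edge to a vertex of degree 2 and six edges to a set $S$. Theorem 3 lets us arrange that deleting any one of these degree-2 vertices makes the multigraph colourable. All of them therefore survive in any critical subgraph.

A cycle through such a vertex enters its cell and has to leave through $S$. A vertex of $S$ can receive $k$ edges, but a 2-factor uses only two of them. When $k>2\cdot 6$, we can arrange that $S$ is too small. The resulting obstruction is a barrier in the sense of Tutte's factor theorem [16].

Encoding a truth value by whether two edges have the same colour is due to Holyer [6], whose NP-completeness theorem was extended to all $k$ by Leven and Galil [9]. We also use the known fact that the Petersen graph stays uncolourable when perfect matchings are added to it (see [11, 12, 4]), and we include its proof. Theorems 1 and 3 use no outside results other than the edge-colouring theorems of König and Vizing.

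## 2. Basic gadgets

In Sections 2 and 3, fix $k\ge 3$. Realisable relations are invariant under permutations of the colours. Three are immediate:

- $x\neq y$ is realised by one vertex with two terminals.
- $x=y$ is realised by two vertices joined by $k-1$ parallel edges, with one terminal at each.
- The relation
$$\operatorname{Node}(x,r;o,r'):\qquad x\ne r\ \text{ and }\ \{x,r\}=\{o,r'\}$$
is realised by two vertices joined by $k-2$ parallel edges. The *input vertex* carries $x,r$, and the *output vertex* carries $o,r'$.

We use the following rule throughout.

**Composition rule.** Take a conjunction of realisable relations and quantify some of its variables existentially. If each free variable occurs at most once and each quantified variable at most twice, then the resulting relation is realisable.

To see this, take disjoint gadgets for the conjuncts. If a quantified variable occurs twice, join its two terminals into an edge, inserting an equality gadget if that edge would be a loop. If it occurs once, delete its terminal. The terminal can always be put back and coloured, since degrees are at most $k$. For a free variable that does not occur, add a new vertex with one terminal.

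Bold letters denote ordered pairs of colours. A pair is *constant* if its entries coincide, and *mixed* otherwise.

### The ring

With indices modulo 4, define
$$\operatorname{Ring}(x_1,\dots,x_4;o_1,\dots,o_4):\qquad \exists r_1,\dots,r_4\ \ \bigwedge_{j=1}^4\operatorname{Node}(x_j,r_{j-1};o_j,r_j).$$

**Lemma 4.** If $\operatorname{Ring}(x;o)$ holds with $x_1=x_3$ and $x_2=x_4$, then $o_1=o_3$ and $o_2=o_4$.

*Proof.* Suppose $r_j=x_j$ for some $j$. Then $r_{j+1}\in\{x_{j+1},x_j\}$ and $r_{j+1}\ne x_{j+2}=x_j$, so $r_{j+1}=x_{j+1}$. Continuing round the ring gives $r_j=x_j$, and hence $o_j=x_{j-1}$, for all $j$. If there is no such $j$, then $o_j=x_j$ for all $j$. The conclusion holds in both cases. ∎

The following are solutions of the ring constraints.

| | $x$ | $r$ | $o$ |
|---|---|---|---|
| (a) | $(1,2,1,2)$ | $(1,2,1,2)$ | $(2,1,2,1)$ |
| (b) | $(1,2,3,2)$ | $(1,2,3,2)$ | $(2,1,2,3)$ |
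| (c) | $(1,2,3,2)$ | $(1,1,3,3)$ | $(3,2,1,2)$ |
| (d) | $(1,2,3,2)$ | $(1,2,3,3)$ | $(3,1,2,2)$ |
| (e) | any $x\in\{1,2\}^4$ | $(3,3,3,3)$ | $x$ |

**Lemma 5.** For every $n\ge1$ the following relation is realisable:
$$\operatorname{Imp}(\mathbf p;\mathbf q_1,\dots,\mathbf q_n):\qquad \text{if }\mathbf p\text{ is constant, then every }\mathbf q_i\text{ is constant.}$$

*Proof.* Write $(x_1,x_3)\to(o_1,o_3)$ for the realisable relation
$$\exists b,o_2,o_4\ \operatorname{Ring}(x_1,b,x_3,b;o_1,o_2,o_3,o_4).$$
By Lemma 4, a constant pair leads only to constant pairs.

By (a) and (b), every pair leads to some constant pair in one step. By (a), and since $k\ge3$, every constant pair leads to every constant pair in exactly two steps. By (c) and (d), $(i,j)\to(j,l)$ whenever $i\ne j$ and $j\ne l$. So for mixed pairs $(i,j)$ and $(i',j')$, and any $l\notin\{j,i'\}$,
$$(i,j)\to(j,l)\to(l,i')\to(i',j').$$
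The threefold composition of $\to$ is therefore exactly $\operatorname{Imp}(\mathbf p;\mathbf q)$. This settles $n=1$.

For $n=2$, write $\mathbf p=(x_1,x_3)$ and use
$$\exists b,o\quad \operatorname{Ring}(x_1,b,x_3,b;o)\wedge\operatorname{Imp}((o_1,o_3);\mathbf q_1)\wedge\operatorname{Imp}((o_2,o_4);\mathbf q_2).$$
If $\mathbf p$ is constant, then Lemma 4 forces $\mathbf q_1$ and $\mathbf q_2$ to be constant, and (a) allows them to be any constant pairs. If $\mathbf p$ is mixed, then (d) makes both $(o_1,o_3)$ and $(o_2,o_4)$ mixed, so $\mathbf q_1$ and $\mathbf q_2$ are unrestricted.

For $n>2$, use induction and the formula $\exists\mathbf q\ \operatorname{Imp}(\mathbf p;\mathbf q_1,\mathbf q)\wedge\operatorname{Imp}(\mathbf q;\mathbf q_2,\dots,\mathbf q_n)$. ∎

### Disjunction on disjoint variables

**Lemma 6.** The relation $\operatorname{Or}(\mathbf p,\mathbf q)$, stating that $\mathbf p$ or $\mathbf q$ is constant, is realisable.

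*Proof.* The Petersen graph $\Pi$ has exactly six perfect matchings $M_1,\dots,M_6$. Every edge lies in exactly two of them, and any two of them share exactly one edge.

Add $t_i$ parallel copies of $M_i$ to $\Pi$, where $\sum t_i=k-3$. The resulting $k$-regular multigraph has no colouring. Indeed, every colour class would be a copy of some $M_i$. If $n_i$ classes were copies of $M_i$, then $n_i+n_j=1+t_i+t_j$ for all $i\ne j$. Summing over the three pairs in $\{1,2,3\}$ would make an even number equal to an odd one.

Fix a path $uvw$ in $\Pi$ and perfect matchings $M\ni uv$ and $M'\ni vw$. For $1\le s\le k-2$, let $\Pi_s$ be $\Pi$ with $k-2-s$ copies of $M$ and $s-1$ copies of $M'$ added. Form a gadget $Z_s$ from $\Pi_s-v$ by removing the nonadjacent vertices $u$ and $w$ and keeping their edges as terminals.

The terminals coming from $u$ are a single terminal $b_s$ and a bundle $X_s$ of $s$ terminals at a common vertex. Those coming from $w$ are a single terminal $b'_s$ and a bundle $Y_s$ of $k-1-s$ terminals at a common vertex. We identify terminals with their colours, and bundles with their sets of colours.

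*Claim 1. In every colouring of $Z_s$, we have $b_s\in X_s$ or $b'_s\in Y_s$.*

Otherwise we obtain a colouring of $\Pi_s-v$. This multigraph has 9 vertices and $4k$ edges, so each colour is missing at exactly one vertex. A vertex joined to $v$ by $\mu$ edges misses exactly $\mu$ colours. The colouring therefore extends to $\Pi_s$, a contradiction.

*Claim 2. Each alternative in Claim 1 can occur without the other.*

The two perfect matchings containing $uv$ restrict to disjoint perfect matchings of $\Pi-u-v$, and the remaining edges of $\Pi-u-v$ form a matching. So $\Pi-u-v$ is 3-edge-colourable. Extend such a colouring to the two half-edges left by $u$, and give each added matching its own new colour. This yields a colouring of $Z_s$ with $b'_s\notin Y_s$, and hence with $b_s\in X_s$. Exchanging the roles of $u$ and $w$ gives the other colouring. This proves Claim 2.

Now form a chain from $Z_1,\dots,Z_{k-2}$. For each $s<k-2$, join $b'_s$ to $b_{s+1}$, and attach the $k$ terminals of $Y_s$ and $X_{s+1}$ to a new vertex. Then $X_{s+1}=[k]\setminus Y_s$, so
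$$b'_s\in Y_s\iff b_{s+1}\notin X_{s+1}.$$
Since $|X_1|=|Y_{k-2}|=1$, the remaining terminals form two pairs, $\mathbf p'=(b_1,X_1)$ and $\mathbf q'=(b'_{k-2},Y_{k-2})$. If $\mathbf p'$ is mixed, then repeated use of Claim 1 shows that $\mathbf q'$ is constant.

The chain has a colouring with $\mathbf p'$ mixed and $\mathbf q'$ constant. To obtain it, colour every $Z_s$ with $b_s\notin X_s$ and $b'_s\in Y_s$. Then permute the colours of $Z_2,Z_3,\dots$ in turn so that $X_{s+1}=[k]\setminus Y_s$ and $b_{s+1}=b'_s$. The other colourings from Claim 2 give, in the same way, a colouring with $\mathbf p'$ constant and $\mathbf q'$ mixed.

Finally, conjoin $\operatorname{Imp}(\mathbf p';\mathbf p)$ and $\operatorname{Imp}(\mathbf q';\mathbf q)$, and quantify $\mathbf p'$ and $\mathbf q'$. The result is exactly $\operatorname{Or}(\mathbf p,\mathbf q)$. ∎

**Lemma 7.** If $\Gamma_1(x)$ and $\Gamma_2(y)$ are realisable relations on disjoint lists of variables, then $\Gamma_1(x)\vee\Gamma_2(y)$ is realisable.

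*Proof.* We may assume that both relations are nonempty. Quantify $x',y',\mathbf p,\mathbf q$ in the conjunction of
$$\Gamma_1(x'),\qquad\Gamma_2(y'),\qquad\operatorname{Or}(\mathbf p,\mathbf q),$$
$$\operatorname{Imp}\bigl(\mathbf p;(x_1,x'_1),(x_2,x_2'),\dots\bigr),\qquad\operatorname{Imp}\bigl(\mathbf q;(y_1,y'_1),(y_2,y_2'),\dots\bigr).$$
Any solution has $x=x'$ or $y=y'$, and so satisfies the disjunction. Conversely, if $x\in\Gamma_1$, take $x'=x$, any $y'\in\Gamma_2$, a constant $\mathbf p$ and a mixed $\mathbf q$. The case $y\in\Gamma_2$ is symmetric. ∎

## 3. Proof of Theorem 3

In Theorem 3 the two relations share their variables, and the composition rule does not allow a variable to be duplicated. We will instead route each variable to one relation or the other. Parity ensures that its colour is not lost on the way.

Call a tuple *even* if each colour occurs in it an even number of times.

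**Lemma 8.** If $\Gamma$ is a realisable relation of even arity, then the set of even tuples in $\Gamma$ is realisable.

*Proof.* We first realise the set of all even tuples of length $2n$. Define a *switch* with inputs $x_1,x_3$ and outputs $o_1,o_3$ by
$$\exists b,b'\ \operatorname{Ring}(x_1,b,x_3,b;o_1,b',o_3,b').$$
Every solution $(x_1,x_3,o_1,o_3)$ is even, because every tuple of $\operatorname{Node}$ is even and each quantified variable occurs twice. By (e) and (c), a switch can pass any two input colours through either unchanged or exchanged.

Choose a sequence of transpositions of $[2n]$ such that every permutation is the product of a subsequence. Pass $2n$ inputs through the corresponding sequence of switches, and require the outputs in positions $2i-1$ and $2i$ to agree for each $i$. Only even inputs are accepted. Every even input is accepted, since it can be sorted.

Now take a gadget realising $\Gamma(x)$. Add an isolated vertex if necessary to make its order even, and add new terminals $z$ until every vertex has degree $k$. Every colouring of the original gadget extends to the new one.

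In a colouring of the new gadget, each colour appears once at every vertex, so the tuple $(x,z)$ is even. The total number of terminals is even, so $z$ has even length. Moreover, $x$ is even if and only if $z$ is even. Attach the gadget for even tuples to $z$. ∎

### Taps

By Lemma 7, the relation
$$(\mathbf p\text{ and }\mathbf q\text{ are constant})\quad\text{or}\quad(\mathbf f\text{ and }\mathbf f'\text{ are constant})$$
is realisable. Restrict it to even tuples by Lemma 8, and then quantify $\mathbf f'$. The resulting realisable relation $\operatorname{Tap}(\mathbf p,\mathbf q,\mathbf f)$ has three properties.

- **(T1)** If $\mathbf f$ is mixed, then $\mathbf p$ is constant.
- **(T2)** If $\mathbf q$ is mixed, then $\mathbf p$ and $\mathbf q$ agree up to order.
- **(T3)** The relation holds whenever $\mathbf p$ and $\mathbf q$ are both constant. It also holds whenever $\mathbf p=\mathbf q$ and $\mathbf f$ is constant.

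Property (T1) is immediate. In (T2), both $\mathbf f$ and $\mathbf f'$ must be constant, so $(\mathbf p,\mathbf q)$ is even. For (T3), take $\mathbf f'=\mathbf f$.

### Readers

A tap copies a pair only up to order. The next gadget recovers a single colour from three such copies.

Take the ring gadget, join $x_1$ to $x_3$ and $x_2$ to $x_4$, and delete $o_4$. Let $v_1$ be the output vertex of node 1, and let $v_2$ and $v_3$ be the input and output vertices of node 2. Cut the edge $r_1=v_1v_2$ and one of the parallel edges $v_2v_3$ into half-edges.

Now each $v_j$ carries a pair $\mathbf q_j$ of terminals, where $\mathbf q_1$ includes $o_1$ and $\mathbf q_3$ includes $o_2$. The only other terminal is $z=o_3$. The relation $\operatorname{Read}(\mathbf q_1,\mathbf q_2,\mathbf q_3;z)$ realised by this gadget also has three properties.

- **(R1)** Each $\mathbf q_j$ is mixed.
- **(R2)** If there are colours $w_0,\dots,w_3$ such that each $\mathbf q_j$ equals $(w_{j-1},w_j)$ up to order, then $z=w_0$.
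- **(R3)** For every $w_0$ there are $w_1,w_2,w_3$ such that $\operatorname{Read}((w_0,w_1),(w_1,w_2),(w_2,w_3);w_0)$ holds.

The two terminals of $\mathbf q_j$ share a vertex. This gives (R1), and it also allows their colours to be exchanged. In (R2) we may therefore arrange that $o_1=w_0$ and that the two halves of each cut edge agree. Lemma 4 then gives $z=o_1=w_0$. Property (R3) follows from row (e) of the table by permuting colours.

### The union

We may assume $n\ge1$. For $i\in[n]$ and $j\in[3]$, introduce a colour variable $w_{ij}$ and pairs $\mathbf q_{ij},\mathbf f_{ij}$. Write $w_{i0}=x_i$. Define
$$\Phi_1:\quad\Gamma_1(w_{13},\dots,w_{n3})\ \wedge\ \text{every }\mathbf f_{ij}\text{ is mixed},$$
$$\Phi_2:\quad\exists z\ \ \Gamma_2(z_1,\dots,z_n)\wedge\bigwedge_i\operatorname{Read}(\mathbf q_{i1},\mathbf q_{i2},\mathbf q_{i3};z_i).$$
These are realisable relations on disjoint variables, so $\Phi_1\vee\Phi_2$ is realisable by Lemma 7. Quantify every variable except $x_1,\dots,x_n$ in
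$$(\Phi_1\vee\Phi_2)\ \wedge\ \bigwedge_{i,j}\operatorname{Tap}\bigl((w_{i,j-1},w_{ij}),\mathbf q_{ij},\mathbf f_{ij}\bigr).$$
Each $x_i$ occurs once and each other variable occurs twice, so the result is realisable. We show that it equals $\Gamma_1\cup\Gamma_2$.

Consider a solution. If $\Phi_1$ holds, then (T1) gives $x_i=w_{i3}$ for all $i$, so $x\in\Gamma_1$. If $\Phi_2$ holds, then (R1), (T2) and (R2) give $x_i=z_i$ for all $i$, so $x\in\Gamma_2$.

Conversely, if $x\in\Gamma_1$, take every $w_{ij}=x_i$, every $\mathbf q_{ij}$ constant and every $\mathbf f_{ij}$ mixed. If $x\in\Gamma_2$, choose the $w_{ij}$ by (R3), and take $\mathbf q_{ij}=(w_{i,j-1},w_{ij})$, $z=x$ and every $\mathbf f_{ij}$ constant. In both cases all the taps are satisfied, by (T3). ∎

## 4. The main construction

From now on $k\ge13$. We prove the following statement about multigraphs.

**Proposition 9.** There are a loopless multigraph $G$ of maximum degree $k$ and a set $T\subseteq V(G)$, containing a vertex of degree 2, such that:

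1. $G$ has no colouring.
2. For each $t\in T$, some assignment $E(G)\to[k]$ is proper at every vertex other than $t$.
3. No 2-regular subgraph of $G$ contains $T$. (Cycles of length two are allowed.)

### 4.1 Two relations

A *cell* is a gadget with terminals $a,b,c,d,e,p,q$ that realises the union of the following two relations:
$$\textit{idle:}\quad a=b,\ \ d=e;\qquad\qquad\textit{active:}\quad a=c,\ \ b=d,\ \ p=q.$$
In each relation, the terminals not mentioned are unrestricted. A cell exists by Theorem 3.

The *decoder* is the ring with $x_1$ joined to $x_3$ and with node 2 removed. Formally, $\operatorname{Dec}(\alpha,\beta,\delta,\varepsilon,y)$ is the realisable relation
$$\exists u,r_3,r_4,o_4\quad\operatorname{Node}(u,r_4;\beta,\alpha)\wedge\operatorname{Node}(u,\varepsilon;y,r_3)\wedge\operatorname{Node}(\delta,r_3;o_4,r_4).$$

**Lemma 10.** The tuple $(1,2,2,1,2)$ belongs to $\operatorname{Dec}$. Every tuple in $\operatorname{Dec}$ has $\alpha\neq\beta$. If it also has $\delta\ne\alpha$ and $\varepsilon\in\{\alpha,\delta\}$, then $y=\beta$.

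*Proof.* For the first statement, take $u=o_4=2$ and $r_3=r_4=1$. The second follows from the first conjunct. Under the hypotheses of the third, $\operatorname{Node}(\delta,\alpha;o_2,\varepsilon)$ holds for some $o_2$. Then $\operatorname{Ring}(u,\delta,u,\delta;\beta,o_2,y,o_4)$ holds, and Lemma 4 gives $y=\beta$. ∎

### 4.2 The multigraph

Put
$$h=\lfloor (k-1)/2\rfloor,\qquad m=k^2-1.$$
Let $K$ be the complete bipartite graph with sides $A$ and $B$ of size $k$. Fix an edge $j_0$ of $K$, and let $J$ be the set of the other $m$ edges. Partition $J$ arbitrarily into $k+1$ *blocks* of size $k-1$, and write $L(j)$ for the block containing $j$.

For each $i\in[h]$ and $j\in J$, take a cell $C_{ij}$ with terminals $a_{ij},b_{ij},\dots,q_{ij}$. We call $i$ its *row* and $j$ its *column*.

Take one further gadget, the *controller*. Its terminals are
$$\alpha_i,\quad\beta_i,\quad\delta_{iL},\quad\varepsilon_{iL},\quad\pi_j,\quad\kappa_j,\quad y_{ij}\qquad(i\in[h],\ j\in J,\ L\text{ a block}).$$
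For $i\in[h]$ and $j\in J$, let *mode $(i,j)$* be the realisable relation
$$\operatorname{Dec}\bigl(\alpha_i,\beta_i,\delta_{iL(j)},\varepsilon_{iL(j)},y_{ij}\bigr)\ \wedge\ \bigwedge_{j'\ne j}(\pi_{j'}=\kappa_{j'}),$$
with all other terminals unrestricted. The controller realises the union of all $hm$ modes. It exists by Theorem 3.

We obtain $G$ by attaching every terminal of these gadgets to one of the following new vertices. Each resulting edge keeps the name of its terminal.

| New vertex | Incident edges | Degree |
|---|---|---|
| $v_i$, for $v\in A$, $i\in[h]$ | $a_{ij}$ for each $j\in J$ incident with $v$; also $\alpha_i$ if $v$ is an end of $j_0$ | $k$ |
| $v_i$, for $v\in B$, $i\in[h]$ | $b_{ij}$ for each $j\in J$ incident with $v$; also $\beta_i$ if $v$ is an end of $j_0$ | $k$ |
| $D_{iL}$ | $d_{ij}$ for $j\in L$, and $\delta_{iL}$ | $k$ |
| $D'_{iL}$ | $e_{ij}$ for $j\in L$, and $\varepsilon_{iL}$ | $k$ |
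| $P_j$ | $p_{ij}$ for $i\in[h]$, $\pi_j$, and $h$ parallel edges to $U_j$ | $2h+1\le k$ |
| $Q_j$ | $q_{ij}$ for $i\in[h]$, $\kappa_j$, and $k-1-h$ parallel edges to $U_j$ | $k$ |
| $U_j$ | the edges to $P_j$ and $Q_j$ just listed | $k-1$ |
| $t_{ij}$ | $c_{ij}$ and $y_{ij}$ | $2$ |

Let $T$ consist of all the $t_{ij}$ and all the $U_j$. Let $S$ consist of the other new vertices. Then
$$|S|=2kh+2(k+1)h+2m=(4k+2)h+2m.\tag{1}$$

### 4.3 Proof of Proposition 9(1)

Suppose $G$ has a colouring. The controller is in some mode $(i,j)$.

Let $j'\ne j$. Each of the $k-1$ colours at $U_{j'}$ appears on an edge from $U_{j'}$ to $P_{j'}$ or to $Q_{j'}$. Hence at most one colour can appear at both $P_{j'}$ and $Q_{j'}$ on edges not incident with $U_{j'}$. The colour $\pi_{j'}=\kappa_{j'}$ is such a colour, so $p_{ij'}\ne q_{ij'}$. Therefore every cell of row $i$ other than $C_{ij}$ is idle.

Drop the indices from the terminals of $C_{ij}$ and from the five decoder terminals of mode $(i,j)$. Every colour occurs $k$ times at the vertices $v_i$ with $v\in A$, and $k$ times at those with $v\in B$. Cancelling the equal colours $a_{ij'}=b_{ij'}$ for $j'\neq j$ leaves the multiset identity
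$$\{a,\alpha\}=\{b,\beta\}.\tag{2}$$
By Lemma 10, $\alpha\ne\beta$. Hence $a=\beta$ and $b=\alpha$. In particular $a\neq b$, so $C_{ij}$ is active. This gives $c=\beta$ and $d=\alpha$.

The same cancellation at $D_{iL(j)}$ and $D'_{iL(j)}$ gives $\{d,\delta\}=\{e,\varepsilon\}$. Also $d\ne\delta$, since these edges share a vertex. Thus $\delta\ne\alpha$ and $\varepsilon\in\{\alpha,\delta\}$. Lemma 10 now gives $y=\beta=c$. But the edges $y$ and $c$ meet at $t_{ij}$, a contradiction. ∎

### 4.4 Proof of Proposition 9(2)

Fix $i\in[h]$ and $j\in J$. We give one assignment for $t=t_{ij}$ and one for $t=U_j$. It suffices to colour the edges in the table so that the relations of the cells and the controller hold. The first three steps are common to both assignments.

**Step 1: the edges $a,b,\alpha,\beta$.** For each row $i'\ne i$, take a colouring $\varphi$ of $K$. Set $a_{i'j'}=b_{i'j'}=\varphi(j')$ for $j'\in J$, and $\alpha_{i'}=\beta_{i'}=\varphi(j_0)$.

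For row $i$, take a Hamilton cycle of $K$ through $j_0$ and $j$. By König's theorem, the edges outside this cycle can be coloured with $3,\dots,k$. Cutting $j_0$ and $j$ into half-edges splits the cycle into two paths, each starting with one half of $j_0$. Colour both paths alternately with 1 and 2, starting with 1 on the $A$-half of $j_0$ and with 2 on its $B$-half.

Give $a_{ij'}$ and $b_{ij'}$ the colours of $j'$ at its $A$-end and its $B$-end, respectively. Set $\alpha_i=1$ and $\beta_i=2$. Then $a_{ij'}=b_{ij'}$ for $j'\ne j$, and the count that gave (2) shows that $a_{ij}=2$ and $b_{ij}=1$.

**Step 2: the edges $d,e,\delta,\varepsilon$.** In each row and block, set $\delta=\varepsilon=1$, and give the $k-1$ cells distinct values $d=e\in\{2,\dots,k\}$. Do this so that $C_{ij}$ receives the value 2. Then exchange the colours of $d_{ij}$ and $\delta_{iL(j)}$.

Now every cell other than $C_{ij}$ is idle, whatever colours its edges $c,p,q$ receive. The cell $C_{ij}$ has $a=2$ and $b=d=1$, so it is active provided that $c_{ij}=2$ and $p_{ij}=q_{ij}$. Moreover,
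$$\bigl(\alpha_i,\beta_i,\delta_{iL(j)},\varepsilon_{iL(j)}\bigr)=(1,2,2,1).\tag{3}$$

**Step 3: default colours.** Give every $c$-edge colour 2 and every $y$-edge colour 1. In each column $j'$, colour the edges $P_{j'}U_{j'}$ with $1,\dots,h$ and the edges $Q_{j'}U_{j'}$ with $h+1,\dots,k-1$. Set
$$p_{i'j'}=h+i',\qquad q_{i'j'}=i'\quad(i'\in[h]),\qquad\pi_{j'}=\kappa_{j'}=k.$$
Since $2h\le k-1$, the assignment is now proper at every vertex in the table.

**The case $t=t_{ij}$.** Exchange the colours of $p_{ij}$ and $\pi_j$, and those of $q_{ij}$ and $\kappa_j$. Then $p_{ij}=q_{ij}=k$, so $C_{ij}$ is active. Recolour $y_{ij}$ with 2. By (3) and Lemma 10, the controller is in mode $(i,j)$. The assignment is proper except at $t_{ij}$.

**The case $t=U_j$.** Recolour $p_{i'j}$ with $i'$ for every $i'\in[h]$, and recolour the edges $P_jU_j$ with $h+1,\dots,2h$. Then $C_{ij}$ is active, and $\pi=\kappa$ still holds in every column. Choose $j'\in L(j)\setminus\{j\}$, and exchange the colours of $c_{ij'}$ and $y_{ij'}$. By (3) and Lemma 10, the controller is in mode $(i,j')$. The assignment is proper except at $U_j$. ∎

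### 4.5 Proof of Proposition 9(3)

Suppose a 2-regular subgraph $F$ contains $T$. Since $t_{ij}$ has degree 2 in $G$, the edge $c_{ij}$ belongs to $F$. As $F$ meets every edge cut in an even number of edges, it also contains one of the other six edges leaving $C_{ij}$. That edge ends in $S$.

In addition, $F$ contains two edges from each $U_j$ to $S$. All the edges counted are distinct, so
$$hm+2m\le 2|S|.$$
By (1), this says that $(h-2)m\le(8k+4)h$. Since $h\ge6$, it follows that
$$\tfrac23(k^2-1)\le 8k+4,$$
that is, $k^2-12k-7\le0$. This is false for $k\ge13$. ∎

## 5. Simple critical graphs

### Proof of Theorem 1

Let $G$ and $T$ be as in Proposition 9. Choose an edge incident with a vertex $t\in T$ of degree 2, and cut it into two half-edges. This gives a gadget $G^\circ$ with one pair of terminals.

By Proposition 9(1), that pair is mixed in every colouring of $G^\circ$. A colouring does exist: take the assignment for $t$ from Proposition 9(2) and recolour the half-edge at $t$.

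**Combining copies.** For $N\ge1$, the relation "at least one of $\mathbf p_1,\dots,\mathbf p_N$ is constant" is realised by a gadget with $O_k(N)$ vertices. To build it, introduce pairs $\mathbf z_0,\dots,\mathbf z_N$ and require $\mathbf z_0$ to be constant and $\mathbf z_N$ to be mixed. For each $s\in[N]$, use Lemma 7 to require that
$$\mathbf z_{s-1}\text{ is mixed,}\quad\text{or}\quad\mathbf p_s\text{ is constant,}\quad\text{or}\quad\mathbf z_s\text{ is constant.}$$
If all the $\mathbf p_s$ are mixed, these conditions force $\mathbf z_N$ to be constant, which is not allowed. If $\mathbf p_s$ is constant, they are satisfied by taking $\mathbf z_0,\dots,\mathbf z_{s-1}$ constant and the rest mixed.

Attach a copy of $G^\circ$ to each $\mathbf p_s$, and call the resulting multigraph $G_N$. It has no colouring, since the copies force every $\mathbf p_s$ to be mixed.

Let $T_N$ be the union of the $N$ copies of $T$. For each $t\in T_N$, some assignment of colours to $G_N$ is proper except at $t$. Use Proposition 9(2) on the copy containing $t$, which makes its terminal pair constant, and colour the other copies properly.

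**Making the graph simple.** Replace each edge $uv$ of $G_N$ by a *link*: a new copy of $K_{k,k}$ with one edge $u'v'$ deleted, together with the edges $uu'$ and $vv'$. Counting each colour on the two sides of the link shows that $uu'$ and $vv'$ always receive the same colour. Any common colour can be extended over the link.

The resulting graph $\widehat G_N$ is simple and triangle-free, has maximum degree $k$, and has $O_k(N)$ vertices. It has no colouring, but $\widehat G_N-t$ has one for every $t\in T_N$.

**Passing to a critical subgraph.** Let $H$ be a minimal subgraph of $\widehat G_N$ with no colouring. By Vizing's theorem, $H$ has maximum degree $k$ and chromatic index $k+1$. Thus $H$ is $k$-critical. It contains every vertex of $T_N$, so
$$N\le|V(H)|=O_k(N).$$

Let $F$ be a spanning subgraph of $H$ of maximum degree at most 2. For $s\in[N]$, let $W_s$ consist of the vertices of the $s$-th copy of $G^\circ$ and the new vertices of all links attached to that copy. The sets $W_s$ are pairwise disjoint.

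Suppose that every vertex of $W_s\cap V(H)$ has degree 2 in $F$. By parity, $F$ uses both or neither of the two attaching edges of each link in $W_s$. Again by parity, it uses both or neither of the two edges leaving $W_s$. Replace each traversed link by its original edge, and rejoin the cut edge. This turns $F$ into a 2-regular subgraph of $G$ containing $T$, contrary to Proposition 9(3).

Hence each $W_s$ contains a vertex of $H$ whose degree in $F$ is less than 2. There are therefore at least $N\ge c_k|V(H)|$ such vertices, for a constant $c_k>0$ depending only on $k$. Letting $N$ grow gives infinitely many graphs $H$. ∎

### Proof of Corollary 2

In a graph of maximum degree $k$, a *Meredith extension* [11] at a vertex $v$ replaces $v$ by a copy of $K_{k,k-1}$. The edges formerly at $v$ are attached to distinct vertices on the side of size $k$. Grünewald and Steffen [4] proved that a Meredith extension of a $k$-critical graph is $k$-critical; see also [13].

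Apply this operation at every vertex of a graph $H$ constructed above. The result $H'$ is $k$-critical. Its minimum degree is $k-1$, because $H$ has a vertex of degree less than $k$.

Suppose $H'$ has a 2-factor. In each copy of $K_{k,k-1}$, the factor has $2k$ edge-ends on the larger side, and $2k-2$ of them belong to edges going to the smaller side. So exactly two edges of the factor leave the copy. Contracting the copies gives a 2-factor of $H$, a contradiction. ∎

## 6. What remains open

The construction does not settle the 2-factor conjecture for $3\le k\le12$. Theorem 3 and the first two parts of Proposition 9 hold for every $k\ge3$. Only the count in Section 4.5 needs $k\geq13$.

That count uses parity, so it does not obstruct fractional perfect matchings. Thus we do not settle Vizing's weaker conjecture [19] that an independent set in a critical graph contains at most half of the vertices; see [8, 15]. Theorem 1 does show that this conjecture cannot be proved in general by finding a 2-factor, or even a family of disjoint cycles covering all but $o(n)$ vertices.
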